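\documentclass[12pt]{amsart}
\usepackage[left=22mm,right=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\A{\mathbb A}\def\F{\mathbb F}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}\def\PGSO{\mathrm{PGSO}}\def\Sp{\mathrm{Sp}}
\def\disc{\mathrm{disc}}\def\St{\mathrm{St}}
\def\cT{\mathcal T}\def\cM{\mathcal M}\def\sT{\mathsf T}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
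\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\re}{Re}

\title[Hyperbolic manifolds with $b_1=b_2=0$]{Closed hyperbolic $7$-manifolds with vanishing first and second Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed orientable hyperbolic $7$-manifolds of arbitrarily large injectivity radius whose first and second Betti numbers are zero.
They are congruence manifolds of triality type.
We also show that, at every congruence level, their second cohomology comes by endoscopic transfer from modular forms of weight $6$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $Y$ be a closed orientable hyperbolic manifold of dimension $n$.
A basic question is which Betti numbers of $Y$ can vanish.
For $n=3$, Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE} obtained rational homology spheres of arbitrarily large injectivity radius.
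For $n\geq4$ no hyperbolic rational homology sphere is known, and Emery \cite{Eme} excluded arithmetic ones in even dimension $n>4$.

Most results for $n\geq4$ produce cohomology.
Beginning with Millson \cite{Mil}, they show that every arithmetic $Y$ not of triality type has a finite cover with all Betti numbers nonzero \cite{BC13}.
In the other direction, Bergeron and Clozel \cite{BC17} proved that $b_1=0$ for the congruence $7$-manifolds of triality type, as conjectured in \cite{Ber}.
As far as we know, there was no example with $b_2=0$ in any dimension $n\geq4$.

\subsection{The first main theorem: Vanishing in degrees one and two}

\begin{theorem}[Theorem~\ref{thm:main}]
For every $r>0$ there is a closed orientable hyperbolic $7$-manifold $Y$ of injectivity radius greater than $r$ such that
\[
b_1(Y)=b_2(Y)=0.
\]
\end{theorem}

Thus the rational homology of $Y$ lies in degrees $0,3,4,7$.
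We do not determine $b_3(Y)$, so the existence of hyperbolic rational homology spheres remains open.
The manifolds are explicit.
They are attached to groups $G'$ of type ${}^6D_4$ over $\Q$, with a varying cubic field and a level defined at $3$ and $5$.

\subsection{The second main theorem: The endoscopic origin of the second cohomology}

The group $G'$ has an endoscopic group with quotient $\PGL_2$.
Through it, a representation $\pi_\ell$ of $\PGL_2(\Q_\ell)$ transfers to a virtual character $\cT(\pi_\ell)$ of $G'(\Q_\ell)$.

\begin{theorem}[Theorem~\ref{thm:H2}]
Let $\sigma$ be the finite part of an automorphic representation of $G'$ with cohomology in degree $2$ for trivial coefficients.
After twisting $\sigma$ by an automorphic character, there is a cuspidal representation $\pi$ of $\PGL_2(\A)$ of weight $6$ such that $\sigma_\ell$ occurs in $\cT(\pi_\ell)$ for every prime $\ell$.
\end{theorem}

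For lattices defined by quadratic forms, the low degree cohomology was described by theta lifting in \cite{BMM}.
Here we use base change to split $D_4$, the method of \cite{BC17}.
We control the local transfers by the nonnegativity of global multiplicities, a device also used in \cite{Art13} and \cite{Tak}.

The first theorem needs two further steps.
The representations in the second theorem resemble the Saito--Kurokawa representations \cite{PS} and their analogues for $G_2$ \cite{GG}, and a sign decides which of them are automorphic.
In Section~\ref{sec:sign} we prove the required case of this sign condition by means of Fourier coefficients.
We also need a torsion-free level at which every candidate has the wrong sign.
We obtain it by coupling two parahoric subgroups through characters that do not occur in the $\cT(\pi_\ell)$.

\begin{remark}
Our proofs use the stabilization of the ordinary and twisted trace formulas \cite{Art03,MW} and Arthur's classification for $\SO_8$ \cite{Art13}.
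The weighted fundamental lemmas and local results assumed in those works are supplied by the preprints \cite{HD} and \cite{AGIKMS}.
\end{remark}

\part{Preliminaries}

\section{General notation}

\subsection{The cubic fields}

Let $n$ be a power $210^j$ with $j\geq1$.
Let $E=\Q(\vartheta)$, where $\vartheta$ is a root of
\[
\Phi(x)=x^3+16x^2+(n^2-16)x-1.
\]
Write $\A$ for the adeles of $\Q$ and $E_v=E\otimes\Q_v$.

\begin{lemma}\label{lem:fields}
\begin{enumerate}
\item The field $E$ is cubic with one real place, and $|d_E|\to\infty$ as $j\to\infty$.
\item For $q=3,5$, the algebra $E_q$ is the product of $\Q_q$ and a ramified quadratic field.
\item If $E_\ell$ is a field, then it is unramified and $\ell\geq11$.
\item Let $\chi$ be a quadratic Hecke character of $E$ trivial on $\A^\times$. If $\chi$ is unramified at the primes not dividing $15$, then it is unramified.
\end{enumerate}
\end{lemma}

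\begin{proof}
We have $\Phi(1)=n^2$, $\Phi'(1)=n^2+19$ and $\Phi(-1)=30-n^2$, and $\Phi'>0$ on $\R$.
So $\Phi$ is irreducible with one real root.
The elements $\vartheta$ and $1-\vartheta$ have norms $1$ and $n^2$.
By the finiteness theorem for $S$-unit equations, each field occurs for finitely many $j$.
This proves (1).
Assertion (2) holds because $\Phi\equiv(x+1)^2(x-1)$ modulo $15$ and $\ord_q\Phi(-1)=1$.

Modulo each $\ell\mid n$, the root $1$ is simple.
Hence $E_\ell$ is not a field for these $\ell$, and $(1-\vartheta)$ is the square of an ideal.
If $\ell\nmid n$ is totally ramified, then $\Phi\equiv(x-u)^3$ with $3u\equiv-16$ and $u^3\equiv1$.
So $\ell$ divides $16^3+27=7\cdot19\cdot31$.
For $\ell=19$ we get $u=1$ and $n^2\equiv0$.
For $\ell=31$ we get $u=5$ and $n^2\equiv-64$.
Both are impossible, which proves (3).

For (4), let $y\in\{\vartheta,1-\vartheta\}$.
The character $\chi$ is trivial at infinity, and $\chi_w(y)=1$ wherever $\chi_w$ is unramified.
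If $\chi$ ramifies above $q\in\{3,5\}$, it ramifies on the quadratic factor of $E_q$.
The component of $y$ in $\Q_q$ is a square, since $\Nm y$ is a square and so is the norm of any unit of the quadratic factor.
Thus $(\chi_q(\vartheta),\chi_q(1-\vartheta))=((\frac{-1}q),(\frac2q))$.
This is $(-1,-1)$ for $q=3$ and $(1,-1)$ for $q=5$.
These two vectors are independent, so the product formula excludes ramification.
\end{proof}

We call $\ell$ \emph{inert} if $E_\ell$ is a field.
Let $\widetilde E$ be the Galois closure of $E$, and let $k$ be its imaginary quadratic subfield.

\subsection{The groups}

Let $G$ be the quasi-split adjoint group of type $D_4$ over $\Q$ attached to $E$.
Fix a pinning with Borel pair $(B,T)$ and absolute Weyl group $W$.
We identify roots with coroots and put
\[
\alpha_1=e_1-e_2,\quad\alpha_2=e_2-e_3,\quad\alpha_3=e_3-e_4,\quad\alpha_4=e_3+e_4,\quad\beta=e_1+e_2,\quad\rho=(3,2,1,0).
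\]
If $E_v$ has a factor $\Q_v$, we let $\alpha_1$ correspond to it.
Then $G_{\Q_v}=\PGSO(V)$, where $V$ is the sum of three hyperbolic planes and the norm form of the other factor.

The outer simple roots define $\alpha\colon T\to\Res_{E/\Q}\mathbb G_m$.
An automorphic character of $G$ is trivial on all coroots.
It therefore restricts to $T$ as $\chi\circ\alpha$, where $\chi$ is a quadratic Hecke character of $E$ trivial on $\A^\times$.
We denote it also by $\chi$.

The Hasse principle for the simply connected cover gives an inner form $G'$ with
\[
G'(\A_f)=G(\A_f),\qquad G'(\R)=\SO_0(7,1),\qquad\text{while}\quad G(\R)=\SO_0(5,3).
\]
The group $G'$ is anisotropic, because the type of its proper real parabolic subgroups is not stable under triality.

A root system with Galois action is called \emph{thin} if it has type $\emptyset$, $A_1$ or $A_2$, or has type $3A_1$ or $4A_1$ and some Galois element permutes three factors cyclically.
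A quasi-split group is thin if its root system is.
Endoscopic groups and central extensions of thin groups are thin.

\begin{lemma}\label{lem:thin}
Let a Galois group act on the root system $D_4$, with image in the outer automorphism group of order divisible by $3$.
Then every proper stable root subsystem is thin.
\end{lemma}

\begin{proof}
The remaining proper subsystems have type $2A_1$ or $A_3$.
Those of either type form three $W$-classes, which triality permutes cyclically.
An element of $3$-power order inducing triality thus stabilizes none of them.
In particular it acts nontrivially on the factors of a stable $3A_1$ or $4A_1$.
\end{proof}

\subsection{Cubes}

We follow \cite{GS}.
Let $P=MN$ be the Heisenberg parabolic subgroup of $G$.
The root $\beta$ extends to a character of $M$.
Let $Q$ be the other maximal standard parabolic subgroup over $\Q$.
Let $U_i$ be the relative root group of $\alpha_2+i\alpha$, so that $N=U_0U_1U_2U_3U_\beta$.

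Fix a nontrivial character $\psi$ of $\Q\backslash\A$.
A \emph{cube} $\Sigma=(a,e,f,b)\in\Q\oplus E\oplus E\oplus\Q$ defines a character $\psi_\Sigma$ of $N$, with components $a,e,f,b$ on $U_3,U_2,U_1,U_0$.
Define $\Sigma^m$ by $\psi_{\Sigma^m}(u)=\psi_\Sigma(mum^{-1})$.
We choose coordinates in which $U_\alpha$ acts by translating the polynomial
\[
p_\Sigma(x)=a\Nm x+\Tr(ex^\#)+\Tr(fx)+b\qquad(x\in E,\ xx^\#=\Nm x).
\]
The Weyl element of $M$ reverses the four coordinates up to signs.
The discriminant satisfies $\Delta(1,0,f,b)=b^2+4\Nm f$ and $\Delta(\Sigma^m)=\beta(m)^2\Delta(\Sigma)$.

Let $\Sigma$ be nondegenerate, that is, $\Delta(\Sigma)\neq0$.
Geometrically $\Sigma$ is conjugate to $(1,0,0,1)$.
Its stabilizer $M_\Sigma$ has two components.
The identity component is a two-dimensional torus, and the other component is given by $\beta=-1$.
We call $\Sigma$ \emph{reversible} over a field if the second component has a point over that field.

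Suppose that $E_v$ is not a field, and write $V=X\oplus V_0\oplus X^*$, where $X$ is the isotropic plane fixed by $P$.
Then a cube over $\Q_v$ is a pair of vectors of $V_0$, and it is nondegenerate if they span a nondegenerate plane.
On $\GL(X)\times\SO(V_0)$, the character $\beta$ is the determinant on $X$.

\subsection{Trace formulas}

Let $\widetilde G$ be a reductive group or a twisted space, and let $\lambda$ be an infinitesimal character.
We use the stabilization in the form
\begin{equation}\label{eq:stab}
I^{\widetilde G}_{\disc,\lambda}(f)=\sum_{H}\iota(\widetilde G,H)\sum_{\lambda'\mapsto\lambda}S^{H}_{\lambda'}(f^H).
\end{equation}
See \cite{Art03} and \cite[X.8.1]{MW}.
Here $H$ runs over the elliptic endoscopic data, with unitary auxiliary data, $\iota(\widetilde G,H)>0$, and $S^H_{\lambda'}$ is stable.
The left side is a combination of (twisted) characters of constituents of representations unitarily induced from discrete automorphic representations of Levi subgroups.
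For a connected group and regular $\lambda$ it is the trace on the discrete spectrum, since each other term needs a nontrivial Weyl element fixing $\lambda$.

Local transfer takes stable virtual characters to virtual characters.
It preserves temperedness and commutes with parabolic induction and with projection to infinitesimal characters \cite{MW}.

\section{Construction of the manifolds}\label{sec:construction}

For each prime $\ell$, let $K_\ell^\circ$ be the special parahoric subgroup defined by the pinning.
It contains the maximal compact subgroup $T_\ell^\circ$ of $T(\Q_\ell)$.
Put $K_\ell=K_\ell^\circ$ for $\ell\nmid15$.

Let $q\in\{3,5\}$.
The fixed group of the pinned involution of $G_{\Q_q}$ is $\SO_7$, and $\SO_7(\Z_q)$ maps onto the reductive quotient $\SO_7(\F_q)$ of $K_q^\circ$.
Let $K_q\subset K_q^\circ$ be the inverse image of the standard parabolic subgroup with Levi factor $\GL_1\times\GL_1\times\SO_3$.
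The first two factors give $t_1,t_2\colon K_q\to\F_q^\times$.
Let $\epsilon_{i,q}$ be the Legendre symbol of $t_i$.
The group $K=\prod_\ell K_\ell$ has the following group of four characters:
\begin{equation}\label{eq:chars}
1,\qquad\epsilon_{1,3}\,\epsilon_{1,5},\qquad\epsilon_{2,3}\,\epsilon_{1,5}\epsilon_{2,5},\qquad\epsilon_{1,3}\epsilon_{2,3}\,\epsilon_{2,5}.
\end{equation}
Let $K'$ be their common kernel, and put
\[
\Gamma=G'(\Q)\cap K',\qquad Y_E=\Gamma\backslash\mathbb H^7.
\]

\begin{proposition}\label{prop:manifold}
The group $\Gamma$ is torsion-free, so $Y_E$ is a closed orientable hyperbolic manifold.
Its injectivity radius tends to infinity with $|d_E|$.
\end{proposition}

\begin{proof}
Let $\gamma\in\Gamma$ have prime order.
The order is $2$ or $3$, since $K_3$ is a pro-$\{2,3\}$ group.
Let $q\in\{3,5\}$ be prime to the order.
Then $\gamma$ is conjugate in $K_q$ to an element of $(\GL_1\times\GL_1\times\SO_3)(\Z_q)$.
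If $t_1(\gamma)=t_2(\gamma)=1$, this element is a nontrivial rotation in one plane, and its centralizer has root system $A_3$.
The centralizer is defined over $\Q$, so this contradicts Lemma~\ref{lem:thin}.
Hence $(t_1(\gamma),t_2(\gamma))\neq(1,1)$ at $q$.

Taking $q=5$ excludes order $3$.
If the order is $2$, taking $q=3$ shows that $\epsilon_{1,3}(\gamma)$ or $\epsilon_{2,3}(\gamma)$ is $-1$.
But $\epsilon_{1,5}(\gamma)=\epsilon_{2,5}(\gamma)=1$, because $-1$ is a square modulo $5$.
So $\gamma\notin K'$, a contradiction.

Now let $\gamma\in\Gamma$ have translation length $l>0$.
Then $\gamma^2$ lifts to a rational point of the simply connected cover.
The traces of the powers of this lift in the vector representation lie in $\mathcal O_E$, and their conjugates are the half-spin traces.
The spectral radii are $e^{2l}$ and $e^{l}$, so one of the first eight traces is irrational.
Its discriminant gives $|d_E|\leq(16e^{16l})^6$.
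\end{proof}

\part{Local representation theory}

\section{Cohomological representations}

\subsection{Adams--Johnson packets}

An irreducible unitary representation with regular integral infinitesimal character is a module $A_{\mathfrak q}(\lambda)$ \cite{SR,VZ}.
Its \emph{type} is the root system of the noncompact simple factors of the Levi subgroup of $\mathfrak q$.
For a complex group we count this root system once.

We use the theorem of Adams and Johnson \cite{AJ}. See \cite{NP} for the parameters in unequal rank.
An Arthur parameter with regular integral infinitesimal character has $\SL_2$ principal in a Levi subgroup $\widehat L$.
Its packet consists of the $A_{\mathfrak q}(\lambda)$ whose Levi subgroup $L$ is dual to $\widehat L$.
The sum $\sum e(L)A_{\mathfrak q}(\lambda)$, where $e$ is the Kottwitz sign, is stable.
Its transfer to an inner form is the analogous sum times the Kottwitz sign of that form.
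If the parameter comes from an endoscopic group, the transfer of the stable sum of that group is a signed sum over the packet, up to a constant of modulus one.
All the signs agree when the endoscopic element is the image of $-1\in\SL_2$.

Let $\varsigma$ be the diagram automorphism exchanging $\alpha_3$ and $\alpha_4$.
The parameters of $G(\R)$ with infinitesimal character $\rho$ are indexed by the $\varsigma$-stable subsets $I\subset\{1,2,3,4\}$, which we write as words.
Let $\Theta_I$ be the stable sum.

There are three classes of positive systems stable under a Cartan involution of $G(\R)$.
In the $j$th class, $1\leq j\leq3$, the coordinate $e_j$ belongs to the factor $\SO(3)$ of the maximal compact subgroup.
Thus $\alpha_1$ is compact only for $j=3$, and $\alpha_2$ only for $j=1$.
Let $A(I,j)$ be the corresponding modules.
The module $A(I,2)$ lies only in the packet of $I$.
The remaining unitary representations with infinitesimal character $\rho$ are
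\begin{equation}\label{eq:five}
A(\emptyset,1),\quad A(\emptyset,3),\quad A(34,1),\quad A(34,3),\quad A(234,1).
\end{equation}

\begin{lemma}\label{lem:span}
A stable combination of unitary representations of $G(\R)$ with infinitesimal character $\rho$ is a combination of the $\Theta_I$.
\end{lemma}

\begin{proof}
After subtracting multiples of the $\Theta_I$, only the modules \eqref{eq:five} occur.
In a stable virtual character, the constituents of largest Langlands exponent fill whole $L$-packets.
Each $L$-packet meeting \eqref{eq:five} has three members, like a discrete series packet of $\SO(4,2)$, and at most two of them are in \eqref{eq:five}.
So the remainder is zero.
\end{proof}

On $G'(\R)$ the packet of $I$ has one member $A'(I)$.
Put
\[
A^0=A(34,2),\quad A^+=A(134,2),\quad A^-=A(134,3)=A(34,3),\quad A'=A'(134)=A'(34).
\]
The module $A'$ is the only irreducible unitary representation of $G'(\R)$ with cohomology in degree $2$ for trivial coefficients.
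For $I=134$, the Levi subgroup is locally $\mathrm U(1,1)\times\SO(3,1)$ for $A^+$, and $\mathrm U(2)\times\SO(3,1)$ for $A^-$ and $A'$.
Also $e(G'_\R)=1$.
The four modules lie only in the packets of $34$ and $134$, and their coefficients are as follows.
\begin{equation}\label{eq:table}
\begin{array}{c|rrrr}
&A^0&A^+&A^-&A'\\\hline
\Theta_{34}&1&0&1&1\\
\Theta_{134}&0&1&-1&-1\\
\Theta_{134}^{\mathrm{end}}&0&1&1&\zeta
\end{array}
\end{equation}
The last row is the transfer for the endoscopic element $\beta(-1)\in\widehat T$, which is the image of $-1\in\SL_2$.
The constant $\zeta$ has modulus one.

\subsection{Base change to the complex group}

By Enright \cite{Enr}, the irreducible unitary representations of $G(\C)$ with infinitesimal character $(\rho,\rho)$ are the $J_I$, $I\subset\{1,2,3,4\}$.
Here $J_I$ is induced from a unitary character of the Levi subgroup with simple roots $I$.
Complex conjugation takes $J_I$ to $J_{\varsigma I}$.
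For $I=\varsigma I$, let $\widetilde J_I$ be a twisted character of $J_I$.

Put $\lambda_0=(2,2,2,0)=\rho-(e_1-e_3)$.
This weight is dominant, fixed by $\varsigma$, and singular exactly on $\alpha_1$ and $\alpha_2$ among the simple roots.
Let $\Psi$ be translation from $\rho$ to $\lambda_0$.
It multiplies a character by the character of the adjoint representation and projects to $\lambda_0$.
This description makes sense on the base change space, through the norm map, and on its endoscopic groups.
So $\Psi$ commutes with transfer.
It kills an irreducible representation whose $\tau$-invariant contains $\alpha_1$ or $\alpha_2$.
It takes any other to a nonzero representation of the same Gelfand--Kirillov dimension \cite{Vog}.

We call a twisted virtual character $\Theta$ \emph{negligible} if $\Psi\Theta$ is a combination of tempered characters.

\begin{lemma}\label{lem:negligible}
\begin{enumerate}
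\item If $I\neq34$, then $\widetilde J_I$ is negligible.
\item On a twisted endoscopic group, let $\Theta$ be a stable combination of unitary representations, none of type $2A_1$, with infinitesimal character corresponding to $\rho$. Then its transfer is negligible.
\item If the base change of $\sum c_I\Theta_I$ is negligible, then $c_{34}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\varsigma$-stable set other than $34$ is empty or meets $\{1,2\}$.
In the first case the representation is tempered, and so is its translate, because $\varsigma\lambda_0=\lambda_0$.
In the second case $\Psi$ kills it.
This proves (1).

For (2), consider a constituent $A_{\mathfrak q}(\lambda)$ and identify its infinitesimal character with $\rho$.
The simple roots of its type have height one, so they form a subset $I\subset\{1,2,3,4\}$.
The Cartan involution acts on the root lattice by an element of $W\varsigma$.
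It fixes $\rho$ by unitarity, so it equals $\varsigma$.
Hence $I$ is $\varsigma$-stable and is not $34$.
As above, $\Psi\Theta$ is tempered, and so is its transfer.

For (3), we have $\Psi\sum c_I\Theta_I=c_\emptyset\Psi A(\emptyset,2)+c_{34}\Psi A^0$.
The group $G(\C)$ has only one tempered representation with infinitesimal character $(\lambda_0,\lambda_0)$.
Its twisted character is therefore proportional to the nonzero base change of $\Psi\Theta_\emptyset=\Psi A(\emptyset,2)$.
So $c_{34}\Psi A^0$ agrees with a multiple of $\Psi A(\emptyset,2)$ on norms, and hence near the identity.
The second representation has maximal Gelfand--Kirillov dimension and the first does not.
Their characters have different orders of growth at the identity \cite{BV}, so $c_{34}=0$.
\end{proof}

\section{Endoscopic transfer at the finite places}\label{sec:finite}

Let $H$ be the endoscopic group of $G$ attached to $\beta(-1)$, with the $L$-embedding given by the pinned Galois action.
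It has maximal torus $T$ and roots $\pm\beta,\pm\alpha_1,\pm\alpha_3,\pm\alpha_4$.
The root $\beta$ gives a map $H\to\PGL_2$, which is surjective on local points.
For an infinite-dimensional irreducible representation $\pi$ of $\PGL_2(\Q_\ell)$, let $\cT(\pi)$ be the Whittaker-normalized transfer to $G(\Q_\ell)$ of its pullback to $H$.

For a character $\xi$ of $\Q_\ell^\times$, put $I(\xi)=\Ind_P^G(\xi\circ\beta)$, with normalized induction.
Since $M$ is also a Levi subgroup of $H$, we have
\begin{equation}\label{eq:principal}
\cT(\pi)=I(\xi)\qquad\text{if $\pi$ is the principal series induced from $\xi$.}
\end{equation}
An \emph{exponent} is a character occurring in the normalized Jacquet module for the Borel subgroup.
Transfer commutes with Jacquet modules \cite{Hir}, \cite[Appendix C]{Xu}.
The formula is a sum over the Galois-fixed cosets in $W_H\backslash W$, and these correspond to the positive roots $\gamma$ defined over $\Q_\ell$.
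It shows that every exponent of $\cT(\pi)$ has the form
\begin{equation}\label{eq:exponents}
\lambda(\gamma,\xi)=(\xi\circ\gamma)\prod_{\delta>0,\ \delta\perp\gamma}|\delta|^{-1/2},
\end{equation}
with such a root $\gamma$ and an exponent $\xi$ of $\pi$.
Note that $\gamma$ pairs to $1$ with some coroot defined over $\Q_\ell$.

We call $\cT(\pi)$ \emph{positive} if it is a scalar multiple of the character of a representation.
In that case \eqref{eq:exponents} contains every exponent of every constituent.

\begin{proposition}\label{prop:local}
Suppose that $\cT(\pi)$ is positive, and let $\sigma$ be a constituent.
\begin{enumerate}
\item Let $\chi$ be a character of $G(\Q_\ell)$, and let $\epsilon$ be a character of $K_\ell$ trivial on the pro-$\ell$ Iwahori subgroup.
If $\epsilon$ occurs in $\sigma\otimes\chi$, then $\epsilon=\chi\cdot(\xi\circ\gamma)$ on $T_\ell^\circ$ for some $\gamma,\xi$ as in \eqref{eq:exponents}.
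\item If $\sigma^{K_\ell}\neq0$, then $\sigma$ is a subquotient of $I(\xi)$ for an unramified character $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The vectors fixed by the pro-$\ell$ Iwahori subgroup inject $T_\ell^\circ$-equivariantly into the Jacquet module.
This proves (1).
In (2), it follows that $\pi$ has an unramified exponent $\xi$.
By \eqref{eq:principal}, we may assume that $\pi=\mu\St$ and $\xi=\mu|\cdot|^{1/2}$, with $\mu$ unramified and $\mu^2=1$.
Write $\lambda(\gamma)=\lambda(\gamma,\xi)$.

We have $\langle\re\lambda(\gamma),\gamma\rangle=1$, so no exponent has antidominant real part.
By the Gindikin--Karpelevich formula, a $K_\ell^\circ$-spherical representation is a Langlands quotient of an unramified principal series, and so has such an exponent.
Hence $\ell=q\in\{3,5\}$.
The real parts $(x_1,x_2,x_3)$ are then
\[
\begin{array}{c|cccccc}
\gamma&e_1+e_2&e_1+e_3&e_1-e_3&e_1-e_2&e_2-e_3&e_2+e_3\\\hline
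\re\lambda(\gamma)&(0,1,-1)&(0,-1,1)&(0,-1,-1)&(0,-1,-1)&(-1,0,-1)&(-1,0,1)
\end{array}
\]
Their values on the three relative simple coroots are $x_1-x_2$, $x_2-x_3$ and $x_3$.

It suffices to prove that $\lambda(\beta)$ is an exponent of $\sigma$.
Indeed, it is the only one with $x_1+x_2=1$.
So the Jacquet module of $\sigma$ along $P$ has a direct summand all of whose composition factors are $\xi\circ\beta$, and $\sigma$ embeds in $I(\xi)$.

If $\lambda$ is an exponent of $\sigma$ and $\lambda\circ\alpha_i^\vee\neq|\cdot|^{\pm1}$, then $s_i\lambda$ is an exponent too.
Suppose that $\mu\neq1$.
Then $\mu$ remains nontrivial after composition with the norm of the ramified quadratic field.
If $\langle\gamma,\alpha_i\rangle=\pm1$, the rule therefore applies, and $s_i\lambda(\gamma)=\lambda(s_i\gamma)$.
These moves connect all six roots, so $\lambda(\beta)$ occurs.

Suppose that $\mu=1$.
Since $\sigma^{K_q}\neq0$, the Jacquet module for the Levi subgroup with simple roots $\alpha_3,\alpha_4$ has a spherical constituent.
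So $\sigma$ has an exponent other than $(-1,0,1)$.
We use the Iwahori--Hecke algebras of the Levi subgroups, in which $\sT_i\theta_{s_ix}\sT_i=q\theta_x$ for $\langle\alpha_i,x\rangle=1$.
If all exponents of a module take the value $-1$ on $\alpha_i^\vee$, then $\sT_i$ acts by $q$.
If they all take the value $1$, it acts by $-1$.

Suppose that $(-1,0,-1)$ occurs.
Take an irreducible subquotient with this exponent of the Jacquet module for $\{\alpha_1,\alpha_2\}$.
If it had no other exponent, then $\sT_1=q$ and $\sT_2=-1$, against the braid relation.
So $(0,-1,-1)$ occurs.

Suppose that $(0,-1,-1)$ occurs, and argue likewise for $\{\alpha_2,\alpha_3,\alpha_4\}$.
If there were no other exponent, $\sT_3$ would be scalar, and hence so would $\theta_{e_3}$.
Then $\theta_{e_2-e_3}=q^{-1}\sT_2^2$ would have eigenvalues $q^{\pm1}$, whereas $x_2=x_3$.
So $(0,-1,1)$ or $(0,1,-1)$ occurs.
The reflection $s_2$ takes the first to the second by the rule above.
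\end{proof}

\section{Fourier functionals}

\begin{lemma}\label{lem:reversible}
\begin{enumerate}
\item If $E_v$ is not a field, every nondegenerate cube is reversible over $\Q_v$.
\item Let $\ell$ be inert. A nondegenerate cube $(1,0,f,b)$ with $f$ a unit and $b\in\Z_\ell$ is reversible over $\Q_\ell$.
\item A rational cube that is reversible at every place is reversible over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), combine a reflection of the plane spanned by the two vectors, a reflection of its orthogonal complement in $V_0$, and the matching element of $\GL(X)$.

For (2), we first show that $p_\Sigma$ has a zero in $E_\ell$.
If $\ell\mid b$, apply Hensel's lemma at $x=0$.
Otherwise, restrict to the plane $\Tr(fx)=0$.
There $\Nm x=-b$ is an affine part of a plane cubic with good reduction, as $\ell\neq3$.
This cubic has a point over $\Q_\ell$, and none at infinity.
Translating by the zero and applying the Weyl element, we reach a cube with $a=0$.
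Completing the square gives $(0,e,0,b)$.
This is fixed by the element of $T$ with $\alpha_2=1$ and $\alpha=-1$, on which $\beta=-1$.

Assertion (3) is the Hasse principle for torsors under two-dimensional tori \cite{Vos}.
\end{proof}

\begin{lemma}\label{lem:padicsign}
Let $\sigma$ be a subquotient of $I(\xi)$, and let $\Sigma$ be nondegenerate.
An element $m\in M_\Sigma(\Q_\ell)$ with $\beta(m)=-1$ acts on the $(N,\psi_\Sigma)$-coinvariants of $\sigma$ by $\xi(-1)$.
\end{lemma}

\begin{proof}
By exactness we may take $\sigma=I(\xi)$.
The character $\psi_\Sigma$ is given by an even nilpotent element $y$ whose Jacobson--Morozov parabolic is opposite to $P$.
Suppose that $\psi_\Sigma$ is trivial on $N\cap P'$ for a conjugate $P'$ of $P$, with nilradical $\mathfrak n'$.
Then $\mathfrak n'$ meets $y+\mathfrak p$.
The latter is the $N$-saturation of the Slodowy slice, so it meets $\overline{Gy}=G\mathfrak n'$ only in $Ny$.
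The Jacobson--Morozov resolution is birational, so $P'$ is opposite to $P$.
Thus only the open Bruhat cell contributes.
Its contribution is a line, given by integration over $N$, on which $m$ acts by $\xi(\beta(m))^{-1}$.
\end{proof}

\begin{lemma}\label{lem:realsign}
Let $\Sigma$ be a nondegenerate real cube, and suppose that $A^-$ has a nonzero continuous $(N,\psi_\Sigma)$-functional.
Then the plane spanned by $\Sigma$ is definite.
Every $m\in M_\Sigma(\R)$ with $\beta(m)=-1$ acts on the functional by $-1$.
\end{lemma}

\begin{proof}
Let $\omega$ be the Weil representation of $\mathrm O(5,3)\times\Sp_4(\R)$, with the orthogonal group acting linearly on $\mathcal S(V^2)$.
By Li \cite{Li}, $A^-$ is a quotient of the full theta lift $\Theta(\tau)$ of the holomorphic discrete series $\tau$ of scalar weight $4$.
Indeed, the lowest $K$-type of $A^-$ has highest weight $(3,3;0)$, and $4=3+\frac{5-3}2$.

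Write $\Sigma=(v_1,v_2)$, with Gram matrix $C$.
Let $y_1,y_2$ be a basis of the Lagrangian fixed by the Siegel parabolic.
In the mixed model attached to $X$, let $\mathrm{ev}$ be evaluation at $(y_1,y_2;v_1,v_2)$.
We apply the theorem of Gomez and Zhu \cite{GZ} to the orbits $(2,2)$ and $(3,3,1,1)$.
It says that the map $\phi\mapsto(g\mapsto\mathrm{ev}(\omega(g)\phi))$ realizes the $(N,\psi_\Sigma)$-coinvariants of $\omega$.
It thereby identifies $\Hom_N(\Theta(\tau),\psi_\Sigma)$ with the Fourier functionals of $\tau^\vee$ along the Siegel radical attached to $\pm C$.

On the vector of extreme weight, such a functional gives a multiple of $\exp(\pm2\pi i\tr CZ)$ or its conjugate.
Moderate growth forces $C$ to be definite.
A reflection $g\in\mathrm O(C)\subset\GL_2(\R)$ acts on the functional by $(\det g)^4=1$.
The element $m$ acts on $X$ through such a reflection $g$.
The pair $(m,g)$ fixes the point of evaluation, so it multiplies $\mathrm{ev}$ by the discriminant character $\operatorname{sgn}(\det g)^{(5-3)/2}=-1$.
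Hence $m$ acts by $-1$.
\end{proof}

\part{Global representation theory}

\section{A sign obstruction on the quasi-split group}\label{sec:sign}

\begin{theorem}\label{thm:sign}
There is no discrete automorphic representation $\Pi$ of $G(\A)$ with all the following properties.
\begin{enumerate}
\item $\Pi_\infty\cong A^-$.
\item Each $\Pi_\ell$ is a subquotient of $I(\xi_\ell)$, where $\xi_\ell$ is unramified, and unitary for almost all $\ell$.
\item $\Pi_\ell$ is $K_\ell^\circ$-spherical for every inert $\ell$.
\end{enumerate}
\end{theorem}

Throughout this section we suppose that $\Pi$ exists.
For a smooth form $\varphi\in\Pi$, let $\varphi_\Sigma$ be its $(N,\psi_\Sigma)$-Fourier coefficient.
The main point is to find a nonzero coefficient whose cube is reversible over $\Q$.

\subsection{Fourier--Jacobi coefficients}

\begin{lemma}\label{lem:constant}
The constant term of $\Pi$ along $Q$ is zero.
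\end{lemma}

\begin{proof}
Let $\nu_0=(1,\frac12,\frac12,0)$ be half the sum of the three positive roots orthogonal to $\alpha_2$.
At almost every completely split prime, the real part of the Satake parameter of $\Pi$ lies in $W\nu_0$.
If the constant term is nonzero, then $\Pi$ embeds in $\Ind_R^G(\tau\otimes\nu)$, where $R=B$ or $Q$, the representation $\tau$ is unitary cuspidal, and $\nu$ is real.

Let $R=B$.
The coroots $\alpha_1,\alpha_2$ are real and the infinitesimal character is $\rho$, so $\nu$ is integral on them.
Being Galois-invariant, $\nu$ is integral.
This contradicts $\nu\in W\nu_0$.

Let $R=Q$.
Then $\nu=s\nu_0$ with $s<0$, and $s\nu_0+u\alpha_2\in W\nu_0$ for some $|u|<\frac12$.
In a basis of four orthogonal roots, an element of $W\nu_0$ has coordinates $(0,\frac12,\frac12,\frac12)$ or $(\frac34,\frac14,\frac14,\frac14)$, up to order and signs.
Hence $s=-1$.
So $A^-$ has an exponent whose real part pairs with $\nu_0$ to $-\frac32$.
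But its Langlands exponent is $(1,0,0,0)$, so every such pairing is at least $-1$.
\end{proof}

Let $N'$ be the conjugate of $N$ by the reflection in $\alpha_2$.
Its center is $U_3$, and $U_2U_\beta$ and $X'=U_{-\alpha_2}U_\alpha$ give a polarization.
It is normalized by the group $\Res_{E/\Q}\SL_2$ with upper unipotent subgroup $U_1$, over which the metaplectic cover splits.
Let $\omega$ be the Weil representation, and let $\theta_\phi$ be the theta function of $\phi\in\mathcal S(X'(\A))$.
Following \cite{Ike}, put
\[
F(h)=\int_{N'(\Q)\backslash N'(\A)}\varphi(uh)\overline{\theta_\phi(uh)}\,du\qquad(h\in\SL_2(\A_E)).
\]
Unfolding $\theta_\phi$ and expanding along $U_0$, we find that the $f$th Fourier coefficient of $F$ is
\begin{equation}\label{eq:FJ}
F_f(h)=\int_{X'(\A)}\sum_{b\in\Q}\varphi_{(1,0,f,b)}(xh)\,\overline{\omega(h)\phi(x)}\,dx\qquad(f\in E).
\end{equation}

\begin{lemma}\label{lem:cuspidal}
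The coefficients $\varphi_{(1,0,0,b)}$ vanish, so $F$ is cuspidal.
Moreover, $\Pi$ has a nonzero coefficient for some nondegenerate cube.
\end{lemma}

\begin{proof}
For $b\neq0$, the cube $(1,0,0,b)$ is a pair of isotropic vectors over $\R$, and Lemma~\ref{lem:realsign} applies.
For $b=0$ it is conjugate to $(0,0,0,1)$.
Expand that coefficient along $U_\alpha$.
The nonconstant terms are Whittaker coefficients, and $A^-$ is not generic.
The constant term vanishes by Lemma~\ref{lem:constant}.

For the second assertion we use Fourier--Jacobi coefficients and orbit raising \cite{JLS}, as is done for nonfield cubic algebras in \cite{Tak}.
Since $\Pi$ is infinite-dimensional, it has a nontrivial coefficient along $U_3$.
So some $F$ is nonzero, and by \eqref{eq:FJ} some $\varphi_{(1,0,f,b)}$ with $f\neq0$ is nonzero.
If this cube is degenerate, it is conjugate to $(0,e,0,0)$ with $e\neq0$.
Then the coefficient along $U_2U_3U_\beta$ defined by $e$ is nonzero.
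It gives a nonzero Fourier--Jacobi coefficient along the radical of $Q$.
This is a genuine function on the double cover of $\SL_2(\A)$, because the Weil representation involved belongs to a ternary quadratic form.
A nonzero genuine automorphic function has a nonzero nonconstant Fourier coefficient.
Thus some $\varphi_{(0,e,0,b)}$ with $b\neq0$ is nonzero.
\end{proof}

\subsection{Removing the inert primes}

\begin{lemma}\label{lem:sieve}
Let $\mathcal I$ be a set of inert primes.
Let $F\neq0$ be a smooth cuspidal function of uniform moderate growth on $\SL_2(E)\backslash\SL_2(\A_E)$, fixed by $C_\ell=\SL_2(\mathcal O_{E_\ell})$ for $\ell\in\mathcal I$.
Then $F_f(h)\neq0$ for some $h\in\SL_2(E_\infty)$ and some $f\in E$ that is a unit at every $\ell\in\mathcal I$.
\end{lemma}

\begin{proof}
For $\ell\in\mathcal I$, put $\mathsf q=\ell^3$, and let $\mathsf p_\ell$ be the right average over $U_1(\ell^{-1}\mathcal O_{E_\ell})$.
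At archimedean $h$, the nonzero coefficients $F_f(h)$ have $f$ integral at $\ell$, and $\mathsf p_\ell$ retains those with $\ell\mid f$.
Let $C_\ell'$ be the conjugate of $C_\ell$ by $\operatorname{diag}(\ell^{-1},1)$, and let $\mathsf p_\ell'$ be the average over $C'_\ell$.
For a Weyl element $w\in C_\ell'$, we have
\[
(\mathsf q+1)\,\mathsf p_\ell'F=\mathsf q\,\mathsf p_\ell F+wF.
\]
By the bound of Gelbart and Jacquet \cite{GJ}, the norm of $(\mathsf q+1)\mathsf p_\ell'$ on $C_\ell$-fixed cuspidal functions is at most $\mathsf q^{3/4}+\mathsf q^{1/4}$.
So the norm $c_\ell$ of $\mathsf p_\ell$ on that space satisfies $c_\ell<1$ and $c_\ell\ll\ell^{-3/4}$.

We may take the level of $F$ to be a principal congruence subgroup.
Replacing $C_\ell$ by $C'_\ell$ in it gives an isomorphic homogeneous space of $\SL_2(E_\infty)$.
The Sobolev inequality for cuspidal functions on this fixed space gives $\|\mathsf p_\ell'F\|_\infty\ll\ell^{-3/4}$.
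Hence $\|\mathsf p_\ell F\|_\infty\ll\ell^{-3/4}$, with a constant depending only on $F$.

Let $F^x=\prod(1-\mathsf p_\ell)F$, the product being over $\ell\in\mathcal I$ with $\ell\leq x$.
For the probability measure,
\[
\|F^x\|_2^2\geq c:=\|F\|_2^2\prod_{\ell\in\mathcal I}(1-c_\ell^2)>0.
\]
Expanding closed horospheres equidistribute.
So there is $h\in\SL_2(E_\infty)$ such that the mean of $|F^x(uh)|^2$ over $U_1(\Q)\backslash U_1(\A)$ is at least $c/2$.
If the lemma fails, every nonzero coefficient of $u\mapsto F^x(uh)$ has index divisible by some $\ell\in\mathcal I$ with $\ell>x$.
Parseval's identity then gives $c/2\leq\sum_{\ell>x}\|\mathsf p_\ell F\|_\infty^2\ll x^{-1/2}$.
This is false for large $x$.
\end{proof}

\begin{proposition}\label{prop:goodcube}
The representation $\Pi$ has a nonzero Fourier coefficient for a nondegenerate cube that is reversible over $\Q$.
\end{proposition}

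\begin{proof}
By Lemma~\ref{lem:cuspidal}, some nondegenerate $M(\Q)$-orbit $\mathcal O$ supports $\Pi$, and it contains a cube $(1,0,f,b)$ with $f\neq0$.
By Lemma~\ref{lem:reversible}, the set $R$ of places where $\mathcal O$ is not reversible is a finite set of inert primes.
Let $\Pi^R$ be the space of vectors fixed by $K_\ell^\circ$ for all $\ell\in R$.
Call $\Sigma\in\mathcal O$ \emph{effective} if $\varphi_\Sigma(1)\neq0$ for some $\varphi\in\Pi^R$.
Effective cubes exist, by the Iwasawa decomposition and weak approximation in $M$.
They are integral at $R$.
Choose one with $\sum_{\ell\in R}\ord_\ell\Delta(\Sigma)$ minimal.
By weak approximation again, $\varphi_\Sigma(m)=0$ for $\varphi\in\Pi^R$, $\ell\in R$ and $m\in M(\Q_\ell)$ with $\ord_\ell\beta(m)<0$.

We claim that $\Sigma$ is nonzero modulo each $\ell\in R$.
Put $z=\beta^\vee(\ell)$, and write $K_\ell^\circ zK_\ell^\circ=\bigsqcup u_im_iK_\ell^\circ$ with $u_i\in N$ and $m_i\in M$.
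Then $\ord_\ell\beta(m_i)\leq2$, with equality only for the cosets $uzK_\ell^\circ$, $u\in N(\Z_\ell)$.
Evaluate the Hecke eigenvalue equation for $\varphi_\Sigma$ at $z^{-1}$.
All terms vanish except $\sum_u\psi_{\Sigma/\ell}(u)\varphi_\Sigma(1)$, which must therefore vanish too.
So $\Sigma/\ell$ is not integral, as claimed.

Conjugating by an element of $M(\Q)$ integral at $R$, we may now assume that $\Sigma=(1,0,f,b)$.
Choose $\varphi\in\Pi^R$ with $\varphi_\Sigma(1)\neq0$.
Let $S$ be a nonempty finite set of inert primes, disjoint from $R$, such that $\varphi$ is spherical at the set $\mathcal I$ of all other inert primes.
For $\ell\in S$, average $\varphi$ against $\overline{\psi_\Sigma}$ over a large compact open subgroup of $N(\Q_\ell)$.
This preserves $\varphi_\Sigma(1)$.
Afterwards, if $g_\ell$ fixes $\varphi$ and $\varphi_{\Sigma'}(g)\neq0$, then $\Sigma'$ lies in the open $M(\Q_\ell)$-orbit of $\Sigma$.

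After translating $\varphi$ by an element of $U_0(\R)$, we have $\sum_{b'}\varphi_{(1,0,f,b')}(1)\neq0$.
Let $\phi_\ell$ be the characteristic function of $X'(\Z_\ell)$ for $\ell\in\mathcal I$.
At the other finite places, take the characteristic function of an open subgroup fixing $\varphi$.
At infinity, take a nonnegative function supported near the identity.
Then $F_f(1)\neq0$ by \eqref{eq:FJ}, and Lemma~\ref{lem:sieve} applies to $F$.

Using \eqref{eq:FJ} once more, we get $\varphi_{\Sigma'}(g)\neq0$, where $\Sigma'=(1,0,f',b')$, the element $f'$ is a unit at $\mathcal I$, and every finite component of $g$ fixes $\varphi$.
At $S$, the cube $\Sigma'$ is conjugate to $\Sigma$, so it is nondegenerate and reversible there.
At $\mathcal I$ it is integral.
Lemma~\ref{lem:reversible} shows that it is reversible at every place, and hence over $\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
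Take $\Sigma$ as in Proposition~\ref{prop:goodcube} and $m\in M_\Sigma(\Q)$ with $\beta(m)=-1$.
The nonzero functional $\varphi\mapsto\varphi_\Sigma(1)$ is fixed by $m$.
By Lemma~\ref{lem:padicsign}, each finite component of $m$ acts on it by $\xi_\ell(-1)=1$.
By Lemma~\ref{lem:realsign}, the real component acts by $-1$.
This is a contradiction.
\end{proof}

\part{Global harmonic analysis}

\section{Base change and the exclusion of type \texorpdfstring{$2A_1$}{2A1}}

\subsection{The proper endoscopic terms}

\begin{lemma}\label{lem:thinspectrum}
Let $H_0$ be a thin group over $\Q$ or $k$, with a unitary central character, and let $\lambda$ be regular integral.
At infinity, $S^{H_0}_\lambda$ is a combination of unitary representations, none of type $2A_1$.
\end{lemma}

\begin{proof}
We argue by induction on the number of roots, using \eqref{eq:stab}.
Type $2A_1$ is possible only when the root system is $3A_1$ or $4A_1$.
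In that case, strong approximation shows that the type of a discrete automorphic representation is a Galois-stable set of factors.
Such a set cannot have two elements.

A proper elliptic endoscopic group is thin, and all its simple factors have type $A_1$.
Its stable term at infinity is thus a combination of Adams--Johnson sums, none of type $2A_1$ by induction.
Their transfers are combinations of modules $A_{\mathfrak q}(\lambda)$.
These have the same type as the parameter when the root system of $H_0$ is $3A_1$ or $4A_1$.
\end{proof}

By Lemmas~\ref{lem:thin} and~\ref{lem:thinspectrum}, the proper endoscopic terms of $G$ over $\Q$ or $k$ are, at infinity, combinations of unitary representations from packets whose parameter is not of type $2A_1$.
Over $\Q$, this uses the list of endoscopic groups in Section~\ref{sec:H2}: their derived groups are isogenous to products of groups $\Res\SL_m$, so their stable terms are combinations of Adams--Johnson sums.
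Over $k$, it follows from compatibility with parabolic induction.
Lemma~\ref{lem:span} now gives, over $\Q$,
\[
S^G_\rho=\sum_I\Theta_I\otimes S_I,
\]
where the $S_I$ are distributions on $G(\A_f)$.
For a representation $A$ at infinity, put
\[
\cM(A)=\sum_\sigma m_{\disc}(A\otimes\sigma)\tr\sigma.
\]
We obtain
\begin{equation}\label{eq:S34}
S_{34}=\cM(A^0).
\end{equation}
In the same way, over $k$ the coefficient of $J_{34}$ in the stable term of $G$ is $\cM(J_{34})$.

\begin{lemma}\label{lem:twisted}
Let $F'/F$ be $k/\Q$ or $\widetilde E/k$, and let $\widetilde G$ be the base change space of $G$ for $F'/F$.
\begin{enumerate}
\item Every elliptic endoscopic datum of $\widetilde G$ other than the principal one is thin.
\item There are arbitrarily small compact open subgroups of $G(\A_{F,f})$ whose characteristic functions are principal transfers.
\end{enumerate}
\end{lemma}

\begin{proof}
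The dual of an endoscopic group is the centralizer of a semisimple element of $\widehat G$, embedded diagonally in $\widehat G^{[F':F]}$.
If it is a proper subgroup, Lemma~\ref{lem:thin} applies.
Otherwise put $Z=Z(\widehat G)$ and $Z'=Z^{[F':F]}$.
The datum is given by a class in $H^1(W_F,Z'/Z)$.
Its image in $H^1(W_F,Z')$ under $1-\widehat\theta$, where $\widehat\theta$ is the cyclic shift, is locally trivial.
The module $Z'$ is a direct summand of a permutation module over $\F_2$, so this image is trivial.
The cokernel $Z$ of $1-\widehat\theta$ has no Galois invariants, so the class itself is trivial.
This proves (1).

For (2), use the fundamental lemma at almost all places.
At each remaining place, every function supported close enough to the identity is a transfer.
This follows by descent at the base point of $\widetilde G$, whose centralizer is $G$. See \cite[Section 3.3]{Lab}.
\end{proof}

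\subsection{The two base changes}

\begin{proposition}\label{prop:cubic}
No representation of $G(\A_k)$ unitarily induced from a discrete automorphic representation of a Levi subgroup has a constituent with archimedean component $J_{34}$.
\end{proposition}

\begin{proof}
A proper Levi subgroup over $k$ has type $\emptyset$, $A_1$ or $3A_1$, with transitive Galois action on the factors.
Strong approximation excludes these cases.
So suppose that $\cM(J_{34})\neq0$.
This distribution is positive on the characteristic function of any small compact open subgroup.

Apply \eqref{eq:stab} to base change for $\widetilde E/k$, with a function supplied by Lemma~\ref{lem:twisted}(2).
The infinite place splits, so twisted transfer there is ordinary transfer followed by $J\mapsto J\otimes J\otimes J$.
The principal term contains $J_{34}^{\otimes3}$ with nonzero coefficient.
The other terms do not contain it, by Lemmas~\ref{lem:thinspectrum} and~\ref{lem:twisted}(1).
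Hence $J_{34}^{\otimes3}$ occurs on the left side.

Now $G$ is the split group $\PGSO_8$ over $\widetilde E$.
In its labeling of the roots, the three components have types $34$, $14$ and $13$.
Restrict the inducing forms to the corresponding Levi subgroup of $\SO_8$.
By \cite{Art13}, the three components lie in the local packets of one global parameter.
The local parameters are bounded, since the infinitesimal character is integral and the exponents of unitary cuspidal representations of general linear groups are less than $\frac12$.
A bounded parameter with this infinitesimal character has $\SL_2$ principal in a Levi subgroup with simple roots $I$.
Its packet is $\{J_I\}$, up to the outer automorphism of $\SO_8$ \cite{MR}.
So the global Arthur $\SL_2$ has partition $(3,1^5)$ at one place and $(2^4)$ at the others.
This is impossible.
\end{proof}

\begin{proposition}\label{prop:S34}
We have $S_{34}=0$.
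\end{proposition}

\begin{proof}
Apply \eqref{eq:stab} to base change for $k/\Q$.
At the finite places, fix a function whose principal transfer is the characteristic function $1_C$ of a small compact open subgroup.
At infinity, the left side is negligible by Proposition~\ref{prop:cubic} and Lemma~\ref{lem:negligible}(1).
The nonprincipal terms are negligible by Lemmas~\ref{lem:twisted}(1), \ref{lem:thinspectrum} and~\ref{lem:negligible}(2).
So Lemma~\ref{lem:negligible}(3) gives $S_{34}(1_C)=0$.
By \eqref{eq:S34}, this is the sum of the nonnegative numbers $m_{\disc}(A^0\otimes\sigma)\dim\sigma^C$.
Since $C$ is arbitrarily small, all these multiplicities vanish.
\end{proof}

\section{The second cohomology}\label{sec:H2}

The group $\widehat G$ is simply connected, and its center has trivial Galois invariants and trivial $\ker^1$.
So the elliptic endoscopic data of $G$ correspond to the three Galois orbits in the extended Dynkin diagram.
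They are $G$, the group $H$ of Section~\ref{sec:finite}, and a group isogenous to the product of $\SL_3$ and a torus.

\begin{theorem}\label{thm:H2}
Suppose that $A'\otimes\sigma$ is an automorphic representation of $G'(\A)$.
\begin{enumerate}
\item There are an automorphic character $\chi$ and a cuspidal representation $\pi$ of $\PGL_2(\A)$ of weight $6$ such that, for every $\ell$, the transfer $\cT(\pi_\ell)$ is positive and contains $\sigma_\ell\otimes\chi_\ell$.
\item The representation $A^-\otimes\sigma$ occurs in the discrete spectrum of $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
Among the proper endoscopic terms, only the part of $S^H$ of type $3A_1$ can involve $A^+$, $A^-$ or $A'$.
The proper elliptic endoscopic groups of $H$ are tori, and their transfers are tempered.
So this part equals the corresponding part of the discrete spectrum of $H$.
By strong approximation, $\SL_2(\A_E)$ acts trivially on it.

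The kernel of $H\to\PGL_2$ is the quotient of $\Res_{E/\Q}\SL_2$ by the center of the simply connected cover of $G$.
Its automorphic characters are thus exactly those coming from $G$.
Hence the part in question is the sum of the $\pi\otimes\chi$, each occurring once.
Here $\chi$ runs over the automorphic characters, and $\pi$ runs over the cuspidal representations of $\PGL_2(\A)$ of weight $\langle\rho,\beta\rangle+1=6$.
Put
\[
\cT=\iota(G,H)\sum_{\pi,\chi}\ \bigotimes_\ell\bigl(\cT(\pi_\ell)\otimes\chi_\ell\bigr).
\]
Apply \eqref{eq:stab} to $G$ and $G'$, with the same transfer factors at the finite places.
By \eqref{eq:table} and Proposition~\ref{prop:S34},
\[
\cM(A^+)=\cT+S_{134},\qquad\cM(A^-)=\cT-S_{134},\qquad\cM(A')=\zeta\cT-S_{134}.
\]
Adding the first two identities shows that $\cT$ has nonnegative coefficients.
Since $|\zeta|=1$, the last two give $\cM(A')\leq\cM(A^-)\leq2\cT$ coefficient by coefficient.
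This proves (2) and shows that $\sigma$ occurs in $\cT$.

Distinct pairs $(\pi,\chi)$ contribute distinct representations.
Indeed, for almost all $\ell$, the representation $\pi_\ell$ is induced from an unramified character $\xi_\ell$, which is unitary by Deligne's theorem.
By \eqref{eq:principal}, the spherical constituent then has parameter $\chi_\ell\lambda(\alpha_2,\xi_\ell)$.
Its real part is fixed only by $1$ and the reflection in $\alpha_2$.
So the parameter determines $\chi_\ell$ and $\xi_\ell^{\pm1}$, and strong multiplicity one applies.

Each tensor product in $\cT$ therefore has nonnegative coefficients.
The one containing $\sigma$ is nonzero, so each of its factors is positive.
This proves (1).
\end{proof}

\part{Proof of the vanishing theorem}

\section{The Betti numbers of the manifolds}

\begin{theorem}\label{thm:main}
The closed orientable hyperbolic $7$-manifolds $Y_E$ of Section~\ref{sec:construction} satisfy
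\[
b_1(Y_E)=b_2(Y_E)=0.
\]
Their injectivity radii tend to infinity with $j$.
\end{theorem}

\begin{proof}
The last assertion follows from Lemma~\ref{lem:fields}(1) and Proposition~\ref{prop:manifold}.
The first Betti number of every congruence hyperbolic $7$-manifold of triality type is zero by \cite{BC17}.

Suppose that $b_2(Y_E)\neq0$.
By Matsushima's formula, there is an automorphic representation of $G'$ with real component $A'$ and a nonzero $K'$-fixed vector.
By Theorem~\ref{thm:H2}(1), we may write its finite part as $\sigma\otimes\chi$, where each $\sigma_\ell$ is a constituent of a positive $\cT(\pi_\ell)$.
One of the four characters $\epsilon$ in \eqref{eq:chars} occurs in $\sigma\otimes\chi$.
Proposition~\ref{prop:local}(1) gives, for each $\ell$, a character $\xi_\ell$ and a rational root $\gamma_\ell$ with
\[
\epsilon_\ell=\chi_\ell\cdot(\xi_\ell\circ\gamma_\ell)\quad\text{on }T_\ell^\circ.
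\]

Let $\ell\nmid15$, so that $\epsilon_\ell=1$.
The character $\chi_\ell$ is trivial on coroots.
Restricting to a coroot that pairs to $1$ with $\gamma_\ell$ shows that $\xi_\ell$ is unramified.
Hence $\chi_\ell$ is unramified.
By Lemma~\ref{lem:fields}(4), the character $\chi$ is unramified everywhere, so it is trivial on $K$.

Let $q\in\{3,5\}$.
On the split torus of $\SO_7(\Z_q)$, with coordinates $(t_1,t_2,t_3)$, the character $\epsilon_q$ now has the form $\xi_q(t_it_{i'}^{\pm1})$ with $i\neq i'$.
It is therefore neither $\epsilon_{1,q}$ nor $\epsilon_{2,q}$.
Each nontrivial character in \eqref{eq:chars} has one of these as its component at $3$ or at $5$.
So $\epsilon=1$ and $\sigma^K\neq0$.

By Proposition~\ref{prop:local}(2), every $\sigma_\ell$ is a subquotient of $I(\xi_\ell)$ with $\xi_\ell$ unramified.
For $\ell\nmid15$ it is spherical, and for almost all $\ell$ the character $\xi_\ell$ is unitary.
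By Theorem~\ref{thm:H2}(2), after twisting by $\chi$, the representation $A^-\otimes\sigma$ occurs in the discrete spectrum of $G$.
This contradicts Theorem~\ref{thm:sign}.
\end{proof}

\end{document}
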